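\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\crk}{crk}
\DeclareMathOperator{\adv}{adv}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cyl}{\mathrm{cyl}}

\begin{document}
\title{Factorization norms and three-party communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boolean matrices of bounded $\gamma_2$-norm are signed sums of few blocky matrices, and Boolean matrices of small rank are conjectured to have short communication protocols. We show that both statements fail for three players in the number-on-forehead model.
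\begin{itemize}
\item We construct an explicit total Boolean function on $n$-bit inputs, whose cylinder rank and cylinder norm are polynomial in $n$, but whose randomized communication complexity is $n^{\Omega(1)}$. Thus, the three-party analogue of the log-rank conjecture fails by an exponential margin.
\item The same function has a quantum protocol of cost $O(\log n)$. This is an exponential quantum advantage for a total function against unrestricted randomized protocols.
\item For every $L$, there is a Boolean tensor of cylinder norm at most $5$ that is not a function of $L$ Boolean tensors of norm at most $1$.
\end{itemize}
The main tool is a lifting theorem that turns partial two-party functions into total three-party functions.
\end{abstract}
\maketitle

\section{Introduction}

Given a tensor $M:A\times B\times C\to\mathbb{R}$ with finite index sets, consider its representations
$$M(a,b,c)=\sum_{i=1}^{\ell}\lambda_i\, f_i(a,b)\,g_i(b,c)\,h_i(a,c),$$
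where $f_i,g_i,h_i$ are complex functions of modulus at most $1$. The \emph{cylinder rank} $\crk(M)$ is the smallest possible $\ell$, and the \emph{cylinder norm} $\|M\|_{\cyl}$ is the smallest possible $\sum_i|\lambda_i|$. For matrices, the corresponding notions are the rank and the nuclear norm, and the latter is within a constant factor of the $\gamma_2$-norm.

Tomon \cite{T} discusses two questions on the structure of Boolean matrices: the log-rank conjecture, and its counterpart for the $\gamma_2$-norm. Both say that a matrix with a cheap linear representation must be combinatorially simple, provided that \emph{all} of its entries are $0$ or $1$. In this paper, we show that this principle breaks down for tensors.

\subsection{Tensors of small rank}

In the \emph{number-on-forehead} model \cite{CFL}, three players wish to evaluate a Boolean tensor at $(a,b,c)$. They see $(a,b)$, $(b,c)$ and $(a,c)$, respectively, and they communicate on a shared blackboard. Write $D(M)$ for the deterministic complexity, and $R(M)$ for the public-coin randomized complexity with error $1/3$. As for matrices, $D(M)\geq \log_2\crk(M)$. The log-rank conjecture of Lov\'asz and Saks \cite{LS93} predicts that for two players, this inequality can be reversed up to a polynomial. Our main result shows that for three players it cannot, even if we allow randomness and polylogarithmic factors in the input length.

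\begin{theorem}\label{thm:main}
For every sufficiently large even $r$, there is a Boolean tensor $M_r$, indexed by strings of $r^{O(1)}$ bits and computable in time $r^{O(1)}$, such that
$$\crk(M_r)\leq r^6,\qquad \|M_r\|_{\cyl}=O(r^2),\qquad R(M_r)=\Omega(r^{1/54}).$$
\end{theorem}

For two players, Chattopadhyay, Mande, and Sherif \cite{CMS} found a total function of small \emph{approximate} rank and large randomized complexity, but its exact rank is exponential. For three players, Kelley, Lovett, and Meka \cite{KLM} proved polynomial lower bounds for the deterministic complexity of explicit functions that are easy for randomized protocols. Theorem \ref{thm:main} concerns exact rank, and its lower bound holds for randomized protocols.

\subsection{Quantum communication}

Linial and Shraibman \cite{LS} bound randomized and quantum communication from below by the approximate $\gamma_2$-norm. The multiparty version of this bound \cite{CA,LeeS}, which extends the discrepancy method of \cite{BNS}, is the standard tool for randomized lower bounds in the number-on-forehead model. It also applies to quantum protocols \cite{LSS}, so it cannot separate the two. Our tensors do.

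\begin{theorem}\label{thm:quantum}
The tensor $M_r$ of Theorem \ref{thm:main} has a bounded-error quantum protocol of cost $O(\log r)$, without shared entanglement.
\end{theorem}

For \emph{partial} functions of two players, exponential separations are due to Raz \cite{Raz} and to Klartag and Regev \cite{KR}. We also recall a 2026 preprint of Wang, Wu, and Yang that gives one for a partial function of three players, using the methods of \cite{KLM,AFKLM}. We quote this from memory, and claim no priority for partial functions. To the best of our knowledge, no exponential separation was known for a total function in the number-on-forehead model.

\subsection{Tensors of bounded norm}

A Boolean matrix has $\gamma_2$-norm at most $1$ if and only if it is \emph{blocky}, that is, of the form $\mathbf 1[f(a)=g(b)]$. Conjecture 1.1 in \cite{T}, which goes back to \cite{HHH}, states that Boolean matrices of bounded $\gamma_2$-norm are signed sums of boundedly many blocky matrices. This was recently proved by Beke, Goh, Hatami, Jaffe, and Naylor \cite{BGHJN}. Call a tensor \emph{blocky} if it has the form
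$$\mathbf 1[f(a,b)+g(b,c)+h(a,c)=0],$$
where $f,g,h$ take values in some abelian group. These are exactly the Boolean tensors of cylinder norm at most $1$, see Claim \ref{claim:blocky}. The theorem of \cite{BGHJN} has no analogue here, with any bound.

\begin{theorem}\label{thm:blocky}
For every $L$, there is a Boolean tensor $M$ with $\|M\|_{\cyl}\leq 5$ that is not an entrywise function of any $L$ blocky tensors. In particular, $M$ is not a linear combination of $L$ blocky tensors.
\end{theorem}

\subsection{From partial matrices to tensors}

All three theorems rest on one idea. Partial matrices with the required properties are comparatively easy to find, but two players cannot check that their inputs $(x,y)$ satisfy the promise. We let the third player check it. The index $b$ serves as a key, which encrypts $x$ as $a$ and $y$ as $c$. The pair $(a,c)$ reveals whether the promise holds, but not the answer. This is a private simultaneous messages protocol in the sense of Feige, Kilian, and Naor \cite{FKN}.

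The difficulty is that the third player can talk to the two players who hold the key. To show that this does not help, we use the sifting and positivity arguments of Kelley and Meka \cite{KM}, in the graph form of \cite{KLM,AFKLM}. Those arguments need dense graphs, while the valid pairs $(a,b)$ and $(b,c)$ are extremely sparse in our construction. We overcome this by conditioning on a few values of the key.

\subsection*{Paper organization}
Section \ref{sect:prelim} collects preliminaries, and Section \ref{sect:lift} contains the lifting theorem. We deduce Theorems \ref{thm:main} and \ref{thm:quantum} in Section \ref{sect:main}, and prove Theorem \ref{thm:blocky} in Section \ref{sect:blocky}.

\section{Preliminaries}\label{sect:prelim}

We identify sets with their indicator functions, and write $z_+=\max\{z,0\}$. For a distribution $\nu$, the mean of a function $F$ is denoted by $\nu F$ or $\nu[F]$. Averages over finite sets are uniform unless stated otherwise.

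\subsection{Cylinder intersections}
A \emph{cylinder intersection} is a set of the form $S(a,b)T(b,c)U(a,c)$, where $S,T,U$ are sets of pairs. A deterministic protocol of cost $\ell$ partitions the inputs into at most $2^{\ell}$ cylinder intersections, and its output is constant on each of them \cite{BNS}.

\begin{claim}\label{claim:corruption}
Let $\mu_0,\mu_1$ be distributions on $M^{-1}(0)$ and $M^{-1}(1)$, respectively. If $\mu_0(Z)-2\mu_1(Z)\leq 2^{-k}$ for every cylinder intersection $Z$, then $R(M)=\Omega(k)-O(1)$.
\end{claim}

\begin{proof}
Reduce the error to $1/10$ by repetition, and let $\ell=O(R(M))$ be the new cost. For some value of the random coins, the set $Z_0$ of inputs with output $0$ satisfies $\mu_0(Z_0)-2\mu_1(Z_0)\geq 7/10$. Hence, $2^{\ell-k}\geq 7/10$.
\end{proof}

\subsection{Blocky tensors}

\begin{claim}\label{claim:blocky}
A Boolean tensor $M$ satisfies $\|M\|_{\cyl}\leq 1$ if and only if it is blocky.
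\end{claim}

\begin{proof}
The unit ball of the norm is the convex hull of the compact set of products $fgh$ with $|f|,|g|,|h|\leq 1$. A blocky tensor lies in it, being the average of $\chi(f)\chi(g)\chi(h)$ over the characters $\chi$ of the group. Conversely, let $M=\sum_{i=1}^{\ell}\lambda_if_ig_ih_i$ be a convex combination with positive coefficients. An entry of $M$ is $1$ if and only if $f_ig_ih_i=1$ there for every $i$. Work in the group $(\mathbb{C}^{\times})^{\ell}\times\mathbb{Z}$. Set $f(a,b)=((f_i(a,b))_i,0)$ if no $f_i(a,b)$ vanishes, and $f(a,b)=((1,\dots,1),1)$ otherwise. Defining $g$ and $h$ similarly shows that $M$ is blocky.
\end{proof}

\subsection{Spread matrices}
The following lemma is a form of the sifting and positivity arguments of \cite{KM,KLM}. We include a proof.

\begin{lemma}\label{lemma:spread}
Let $\mathcal A,\mathcal C$ be finite probability spaces, and let $h:\mathcal A\times\mathcal C\to[0,H]$ satisfy $\E_a h(a,c)=1$ for every $c$. Let $0<\varepsilon<1$, let $p$ and $L=p/\varepsilon$ be positive integers, and let $2^D\geq LH^{2L}$. Suppose that $\E[u(a)w(c)h(a,c)]\leq 1+3\varepsilon$ for all functions $0\leq u,w\leq 2^D$ of mean $1$. Then
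$$\E_{a_1,\dots,a_p}\Big(\E_c\prod_{i=1}^p(h(a_i,c)-1)\Big)^2\leq 2(e^6\varepsilon)^p.$$
\end{lemma}

\begin{proof}
Let $\theta=1+3\varepsilon$ and $e_i(a_1,\dots,a_i)=\E_c\prod_{\ell\leq i}h(a_\ell,c)$. Fix $i<L$ and $a_1,\dots,a_i$ with $e_i\leq\theta^i$. We show that $e_{i+1}\leq\theta^{i+1}$ for all $a_{i+1}$ outside a set of measure less than $2^{-D}$. If $e_i<2^{-D}H^i$, then $e_{i+1}\leq He_i\leq 1$. Otherwise, $w=\prod_{\ell\leq i}h(a_\ell,\cdot)/e_i$ has mean $1$ and is at most $2^D$. If the set of $a_{i+1}$ with $e_{i+1}>\theta e_i$ had measure at least $2^{-D}$, then its normalized indicator $u$ would violate the assumption. Therefore,
$$\E e_L^2\leq\theta^{2L}+L2^{-D}H^{2L}\leq 2e^{6p}.$$
Now write $e_L=\sum_{I\subset[L]}\E_c\prod_{i\in I}(h(a_i,c)-1)$. The term indexed by $I$ has mean zero in each variable $a_i$, $i\in I$, so the terms are orthogonal. There are $\binom{L}{p}\geq\varepsilon^{-p}$ terms with $|I|=p$, and they have the same norm.
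\end{proof}

\section{The lifting theorem}\label{sect:lift}

Let $q$ be a prime and let $X,Y\subset\F_q^d$. An \emph{orthogonality problem} is a Boolean function $f$ defined on the pairs $(x,y)\in X\times Y$ with $\langle x,y\rangle=0$.

\begin{definition}[Sampling problem]
The problem $f$ is \emph{$K$-sampling} if there are a distribution $\nu$ on $X$, a random variable $\omega$ determining an element $y=y(\omega)\in Y$, and distributions $\kappa_0(\omega),\kappa_1(\omega)$ on $X$, such that the following hold for $j=0,1$.
\begin{enumerate}
\item $\kappa_j(\omega)$ is supported on $\{x:\langle x,y\rangle=0,\ f(x,y)=j\}$, and $\E_\omega\kappa_j(\omega)=\nu$.
\item For every $F:X\to[0,1]$,
\begin{equation}\label{equ:sampling}
\E_\omega\Big(|\kappa_j(\omega)F-\nu F|-\tfrac18\nu F\Big)_+\leq 2^{-K}.
\end{equation}
\end{enumerate}
\end{definition}

\begin{definition}[Lift]
Let $m=d+2K$. Let $\cB$ be the set of pairs $b=(P,Q)$ of injective linear maps $\F_q^d\times\F_q^K\to\F_q^m$ such that
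$$\langle P(x,\alpha),Q(y,\beta)\rangle=\langle x,y\rangle\qquad\text{for all }x,y\in\F_q^d,\ \alpha,\beta\in\F_q^K.$$
The \emph{lift} of $f$ is the Boolean tensor $M_f$ on $\F_q^m\times\cB\times\F_q^m$, in which $M_f(a,b,c)=1$ if and only if $\langle a,c\rangle=0$, and $a=P(x,\alpha)$, $c=Q(y,\beta)$ for some $x\in X$, $y\in Y$ and $\alpha,\beta$ with $f(x,y)=1$.
\end{definition}

The maps $P(x,\alpha)=(x,\alpha,0)$ and $Q(y,\beta)=(y,0,\beta)$ show that $\cB$ is nonempty. Define a distribution $\mu_j$ on $M_f^{-1}(j)$ as follows. Choose $b,\alpha,\beta$ uniformly, choose $\omega$, choose $x\sim\kappa_j(\omega)$, and set $a=P(x,\alpha)$ and $c=Q(y(\omega),\beta)$. Given $b$, the law of $a$ does not depend on $j$, and we denote it by $\nu_b$.

\begin{theorem}\label{thm:lift}
Let $K$ be a sufficiently large integer, let $k=\lfloor K^{1/18}\rfloor$, and let $q\leq 2^k$. If $f$ is $K$-sampling, then $\mu_0(Z)-2\mu_1(Z)<2^{-k}$ for every cylinder intersection $Z$. In particular, $R(M_f)=\Omega(k)$.
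\end{theorem}

The rest of this section is devoted to the proof. A quantity is \emph{negligible} if its absolute value is at most $2^{-\Omega(K)}$. It stays negligible when multiplied by $2^{O(k^{17})}$. Hence, we may apply \eqref{equ:sampling} and Lemma \ref{lemma:pins} below to nonnegative functions bounded by $2^{O(k^{17})}$, at a negligible error. All implied constants are absolute.

\subsection{Pinning the key}

A \emph{pinning} $\Pi$ is a list of pairs $(\xi,a)\in\F_q^{d+K}\times\F_q^m$, in which the vectors $\xi$ are linearly independent, and so are the vectors $a$. Define
\begin{align*}
\cB_\Pi&=\{(P,Q)\in\cB: P\xi=a\text{ for all }(\xi,a)\in\Pi\},\\
C_\Pi(y)&=\{c\in\F_q^m:\langle a,c\rangle=\langle \xi,(y,0)\rangle\text{ for all }(\xi,a)\in\Pi\}.
\end{align*}
The group $GL_m(\F_q)$ acts on $\cB$ by $(P,Q)\mapsto(gP,g^{-T}Q)$, so $\cB_\Pi$ is nonempty. If $b\in\cB_\Pi$, then $Q(y,\beta)$ lies in the affine subspace $C_\Pi(y)$, which has codimension $|\Pi|$. Let $\mu_j^\Pi$ be $\mu_j$ conditioned on $b\in\cB_\Pi$. Let $\rho_\Pi$ be the law of a uniformly random element of $C_\Pi(y(\omega))$.

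\begin{lemma}\label{lemma:pins}
Let $|\Pi|\leq 2k^{16}$, let $0\leq i\leq 4k$, and let $x,x_1,\dots,x_i,y\in\F_q^d$. Choose $b\in\cB_\Pi$ and $\alpha_1,\dots,\alpha_i$ uniformly. Put $a_\ell=P(x_\ell,\alpha_\ell)$, and let $\Pi'$ be $\Pi$ followed by the pairs $((x_\ell,\alpha_\ell),a_\ell)$.
\begin{enumerate}
\item Except with negligible probability, $\Pi'$ is a pinning. Given $\Pi'$, the key $b$ is uniform in $\cB_{\Pi'}$. The law of $(a_1,\dots,a_i)$ has negligible total variation distance from the uniform distribution.
\item For every $g:\F_q^m\to[0,1]$, the mean of $|\E_\alpha g(P(x,\alpha))-\E_ag(a)|$ is negligible.
\item For every $g:\F_q^m\to[0,1]$, which may depend on $\Pi'$, the mean of
$$|\E_\beta g(Q(y,\beta))-\E_{c\in C_{\Pi'}(y)}g(c)|$$
over the event that $\Pi'$ is a pinning is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $(x_\ell,\alpha_\ell)$ and the first components of $\Pi$ are linearly independent, except with probability at most $iq^{|\Pi|+i-K}$. In this case $\Pi'$ is a pinning, as $P$ is injective. Let $W$ be the span of the second components of $\Pi$. The pointwise stabilizer of $W$ in $GL_m(\F_q)$ preserves $\cB_\Pi$, and it is transitive on the $i$-tuples that are independent modulo $W$. These are all but a negligible fraction of the $i$-tuples. The statement about the conditional law of $b$ is immediate, so (1) follows. By the case $i=2$, the points $P(x,\alpha),P(x,\alpha')$ are independent and uniform up to a negligible error. Thus, (2) follows by computing the second moment.

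For (3), condition on $\Pi'$, and let $W'$ be the span of its second components. The vectors $Q(y,\beta),Q(y,\beta')\in C_{\Pi'}(y)$ are linearly independent, except with negligible probability. The pointwise stabilizer of $W'$ is transitive on the linearly independent pairs in $C_{\Pi'}(y)$. Indeed, such pairs are surjections $\F_q^m\to\F_q^2$ with a given restriction to $W'$. For each of them, we can extend a fixed basis of $W'$ first by preimages of a fixed basis of a complement of the image of $W'$, and then by vectors of the kernel. All but a negligible fraction of the pairs in $C_{\Pi'}(y)$ are linearly independent, so the second moment argument applies again.
\end{proof}

We use (3) together with the following identity. If $\langle x_\ell,y\rangle=0$ for every $\ell$, and $g(c)=0$ unless $c$ is orthogonal to $a_1,\dots,a_i$, then
\begin{equation}\label{equ:density}
\E_{c\in C_{\Pi'}(y)}g(c)=q^i\,\E_{c\in C_{\Pi}(y)}g(c).
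\end{equation}

\subsection{Configurations}

A \emph{configuration of level $t$} consists of the following:
\begin{itemize}
\item a pinning $\Pi$ with $|\Pi|\leq t$;
\item weights $0\leq u(a),v(b),w(c)\leq 2^t$, such that $\E_au\leq 1$, $\E_{b\in\cB_\Pi}v\leq 1$ and $\E_{c\sim\rho_\Pi}w\leq 1$;
\item sets $S(a,b)$, $T(b,c)$, $U(a,c)$, where $U$ contains only orthogonal pairs.
\end{itemize}
Its \emph{advantage} is
$$\adv=\mu_0^\Pi[uvwSTU]-2\mu_1^\Pi[uvwSTU].$$
The advantage is linear in each of $uwU$ and $uvS$. So there are functions $\psi_1$ and $\psi_2$ such that
$$\adv=\E_{a,\,c\sim\rho_\Pi}[uwU\psi_1]=\E_{b\in\cB_\Pi,\,a\sim\nu_b}[uvS\psi_2].$$
Here, $\psi_1(a,c)$ depends only on $\Pi,v,S,T$. The function $\psi_2(a,b)$ is defined by conditioning on $a$ and $b$, so it depends only on $w,T,U$. In particular, $\psi_2$ does not depend on the pinning.

\begin{lemma}\label{lemma:levels}
A configuration of level at most $2k^{16}$ has advantage at most $3$. If its advantage is $\tau\geq 2^{-2k}$, then the following hold.
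\begin{enumerate}
\item There are $U_1\subset U$ and $0<\lambda\leq 2q$ such that $\psi_1\geq\lambda$ on $U_1$, and $\lambda\,\E_{a,\,c\sim\rho_\Pi}[uwU_1]=\Omega(\tau/k)$.
\item There are $S_1\subset S$ and $0<\lambda\leq 4$ such that $\psi_2\geq\lambda$ on $S_1$, and $\lambda\,\E_{b\in\cB_\Pi,\,a\sim\nu_b}[uvS_1]=\Omega(\tau/k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that, up to negligible errors, all sets $U_0\subset U$ and $S_0$ satisfy
\begin{equation}\label{equ:gross}
\mu_0^\Pi[uvwU_0]\leq q\,\E_{a,\,c\sim\rho_\Pi}[uwU_0],\qquad
\mu_0^\Pi[uvwS_0]\leq 2\,\E_{b\in\cB_\Pi,\,a\sim\nu_b}[uvS_0].
\end{equation}
For the first inequality, fix $\omega$ and $x$. By Lemma \ref{lemma:pins}(3) with $i=1$ and \eqref{equ:density}, we may replace the average of $wU_0$ over $\beta$ by $q\,\E_{c\in C_\Pi(y)}[w(c)U_0(a,c)]$. This is a function of $a$, so by Lemma \ref{lemma:pins}(2), we may then replace the average over $\alpha$ by the average over a uniform $a$. Finally, use $\E v\leq 1$.

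For the second inequality, Lemma \ref{lemma:pins}(3) with $i=0$ allows us to replace the average of $w$ over $\beta$ by $\E_{c\in C_\Pi(y)}w$. This is a function of $\omega$ of mean at most $1$. Then apply \eqref{equ:sampling}, for each $b$, to $F(x)=\E_\alpha[uS_0](P(x,\alpha),b)$.

By Lemma \ref{lemma:pins}(2), $\E_{b,\,a\sim\nu_b}[uv]$ exceeds $1$ by at most a negligible amount. Together with \eqref{equ:gross}, this gives $\adv\leq 3$.

Now we prove (1). The pairs with $\psi_1<\tau/8$ contribute at most $\tau/4$ to the advantage. Let $z$ be the contribution of the set $U_0$ of pairs with $\psi_1>2q$. Then $z\geq 2q\,\E[uwU_0]$, so by \eqref{equ:gross}, $z$ exceeds $z/2$ by at most a negligible amount. Hence, $z$ is negligible. The other pairs split into $O(k)$ classes with $\lambda\leq\psi_1<2\lambda$, and one of them contributes $\Omega(\tau/k)$. The proof of (2) is the same, with $2$ in place of $q$.
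\end{proof}

\subsection{Proof of the lifting theorem}

The idea is as follows. We pass to a configuration whose advantage cannot be doubled by a moderate increase of the level. After some cleaning, both $S$ and $U$ are spread. This implies that for almost all $b$ and $c$, the sets $S(\cdot,b)$ and $U(\cdot,c)$ intersect as if they were independent, for both values of the answer. Then no choice of $T$ can give a large advantage.

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Set
$$p=4k,\qquad\varepsilon=k^{-5},\qquad D=k^8,\qquad\Delta=k^{15}.$$
Let $\Phi(t)$ be the maximum advantage of a configuration of level $t$. If the first statement of the theorem fails, then $\Phi(0)\geq 2^{-k}$. The function $\Phi$ is nondecreasing, and $\Phi((k+2)\Delta)\leq 3$ by Lemma \ref{lemma:levels}. So there is an integer $t\leq(k+1)\Delta$ such that
\begin{equation}\label{equ:plateau}
\Phi(t+\Delta)\leq 2\tau,\qquad\text{where }\tau=\Phi(t)\geq 2^{-k}.
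\end{equation}
Fix a configuration of level $t$ and advantage $\tau$. Its pinning $\Pi$ and its set $T$ do not change in what follows.

\medskip\noindent
\emph{Step 1: making $U$ spread.} Let $U_1$ and $\lambda_1$ be given by Lemma \ref{lemma:levels}(1). For $\ell\geq t$, let $\delta(\ell)$ be the maximum of $\E_{a,\,c\sim\rho_\Pi}[u'w'U_1]$ over all weights $0\leq u',w'\leq 2^\ell$ of mean $1$. Then $\lambda_1\delta(t)=\Omega(\tau/k)$, so $2^{-3k}\leq\delta(\ell)\leq 1$. Hence, for some $\ell\leq t+6k^6D$,
$$\delta(\ell+2D)\leq(1+\varepsilon)\delta,\qquad\text{where }\delta=\delta(\ell).$$
Replace $u,w$ by weights attaining $\delta(\ell)$, and let $\delta_c=\E_a[u(a)U_1(a,c)]\in[0,1]$. The set of $c$ with $\delta_c\geq(1-\varepsilon)\delta$ has $w\rho_\Pi$-measure at least $\varepsilon\delta\geq 2^{-D}$. Restrict $w$ to this set, and rescale it to have mean $1$. With $U_1$ in place of $U$, we get a configuration of level $t_1=\ell+D$, and of advantage at least $\lambda_1(1-\varepsilon)\delta=\Omega(\tau/k)$. Note that $t_1+D\leq t+\Delta$.

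Let $h(a,c)=U_1(a,c)/\delta_c$ if $w(c)>0$, and $h(a,c)=0$ otherwise. Draw $a$ with density $u$, and $c$ from $w\rho_\Pi$. Then $h$ satisfies the assumptions of Lemma \ref{lemma:spread} with $H=2^{4k}$ and $L=4k^6$, as $(1+\varepsilon)/(1-\varepsilon)\leq 1+3\varepsilon$. Therefore, the function
$$G_0(a_1,\dots,a_p)=\E_{c\sim\rho_\Pi}\Big[w(c)\prod_{i=1}^p(h(a_i,c)-1)\Big]$$
satisfies
\begin{equation}\label{equ:G0}
|G_0|\leq 2^{4kp},\qquad \E_{a_1,\dots,a_p}\Big[|G_0|\prod_{i=1}^pu(a_i)\Big]\leq\sqrt2\,(e^6\varepsilon)^{p/2}.
\end{equation}

\medskip\noindent
\emph{Step 2: making $S$ spread.} Apply Lemma \ref{lemma:levels}(2) to the new configuration to get $S_1$ and $\lambda\leq 4$. Put
$$\sigma_b=\E_{a\sim\nu_b}[u(a)S_1(a,b)],\qquad\sigma=\E_{b\in\cB_\Pi}[v(b)\sigma_b].$$
Then $\lambda\sigma=\Omega(\tau/k^2)$, so $2^{-2k}\leq\sigma\leq 2$. By Lemma \ref{lemma:pins}(2), $\sigma_b\leq 2$ for all but a negligible fraction of $b$. Set $v(b)=0$ unless $\sigma/2\leq\sigma_b\leq 2$. Then $\E[v\sigma_b]\geq\sigma/3$ still holds. With $S_1$ in place of $S$, we arrive at our final configuration, which has
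\begin{equation}\label{equ:lower}
\adv\geq\lambda\sigma/3=\Omega(2^{-k}/k^2).
\end{equation}
Let $s(a,b)=S_1(a,b)/\sigma_b$ if $v(b)>0$, and $s(a,b)=0$ otherwise. Thus, $s\leq(2/\sigma)S_1$, and $\E_{a\sim\nu_b}[us]=1$ whenever $v(b)>0$. For a function $G$ of $i$ variables, define
$$I_i(G)=\E_{b\in\cB_\Pi}\,\E_{a_1,\dots,a_i\sim\nu_b}\Big[v(b)\,G(a_1,\dots,a_i)\prod_{\ell=1}^iu(a_\ell)s(a_\ell,b)\Big].$$

\begin{claim}\label{claim:sift}
There is $\Lambda=O(k^2)$ such that for every $G:(\F_q^m)^p\to[0,1]$,
$$I_p(G)\leq\Lambda^p\,\E_{a_1,\dots,a_p}\Big[G\prod_{\ell=1}^pu(a_\ell)\Big]+2^{-D+O(k^2)}.$$
\end{claim}

\begin{proof}
Let $\Pi'$ be a pinning that extends $\Pi$ by at most $p$ pairs, and suppose that $\E_{c\sim\rho_{\Pi'}}w\leq 2$. Let $0\leq u'\leq u$ and $0\leq v'\leq v$, and write $\bar u=\E_au'$ and $\bar v=\E_{b\in\cB_{\Pi'}}v'$. Then $\Pi'$, the weights
$$\frac{u'}{\bar u+2^{-D}},\qquad\frac{v'}{\bar v+2^{-D}},\qquad\frac w2,$$
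and the sets $S_1,T,U_1$ form a configuration of level $t+\Delta$. Its function $\psi_2$ is at least $\lambda/2$ on $S_1$, since $\psi_2$ does not depend on the pinning. So \eqref{equ:plateau} gives
\begin{equation}\label{equ:Sspread}
\E_{b\in\cB_{\Pi'},\,a\sim\nu_b}[u'v'S_1]\leq\frac{4\tau}{\lambda}(\bar u+2^{-D})(\bar v+2^{-D}).
\end{equation}
Let $\Lambda=8\tau/(\lambda\sigma)=O(k^2)$. Given $1\leq i\leq p$ and a function $0\leq G\leq 1$ of $i$ variables, put $G'=\E_{a_i}[u(a_i)G]\in[0,1]$. It is enough to prove that
\begin{equation}\label{equ:step}
I_i(G)\leq\Lambda I_{i-1}(G')+2^{-D+O(k^2)},
\end{equation}
as we can then iterate, and finish with $\E v\leq 1$.

Write $a_\ell=P(x_\ell,\alpha_\ell)$ with $x_\ell\sim\nu$, and condition on the list $\Pi'$ formed by $\Pi$ and the first $i-1$ of these samples. Apply Lemma \ref{lemma:pins}(3) to $w$, both with and without the new pairs. This shows that $|\E_{\rho_{\Pi'}}w-\E_{\rho_\Pi}w|$ has negligible mean. So at a negligible error, we may assume that $\Pi'$ is a pinning for which \eqref{equ:Sspread} holds. Apply \eqref{equ:Sspread} to
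$$u'(a)=u(a)G(a_1,\dots,a_{i-1},a),\qquad v'(b)=v(b)\prod_{\ell<i}\frac{\sigma s(a_\ell,b)}{2}.$$
Here, $\bar u=G'(a_1,\dots,a_{i-1})$. We get
$$I_i(G)\leq\Lambda\Big(\frac2\sigma\Big)^{i-1}\E_{\Pi'}\Big[(\bar u+2^{-D})(\bar v+2^{-D})\prod_{\ell<i}u(a_\ell)\Big],$$
up to a negligible error. The term $\bar u\bar v$ contributes at most $\Lambda I_{i-1}(G')$. For the other terms, note that $\bar u\leq1$, that $\E_{\Pi'}[\bar v\prod_{\ell<i}u(a_\ell)]\leq(\sigma/2)^{i-1}\leq 1$, and that $\E_{\Pi'}\prod_{\ell<i}u(a_\ell)\leq 2$ by Lemma \ref{lemma:pins}(1). As $(2/\sigma)^{i-1}=2^{O(k^2)}$, this proves \eqref{equ:step}.
\end{proof}

\noindent
\emph{Step 3: decoupling $c$ from the key.} Consider the following experiment. Choose $b\in\cB_\Pi$ and $\omega$, and then choose $c'\in C_\Pi(y(\omega))$ uniformly. In particular, $c'$ has law $\rho_\Pi$ and is independent of $b$. Write $\|\cdot\|_p$ for the $L^p$-norm with respect to this distribution weighted by $v(b)w(c')$, which has total mass at most $1$. Define
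$$F_{b,c'}(x)=\E_\alpha[u(a)s(a,b)h(a,c')],\qquad\text{where }a=P(x,\alpha),$$
and let $W'=\nu F_{b,c'}$ and $W'_j=\kappa_j(\omega)F_{b,c'}$.

If $v(b)>0$, then $W'-1=\E_{a\sim\nu_b}[us(h-1)]$. As $p$ is even, $\|W'-1\|_p^p=I_p(G_0)$. By Claim \ref{claim:sift} and \eqref{equ:G0},
$$\|W'-1\|_p^p\leq\sqrt2\,\big(e^3\Lambda\sqrt\varepsilon\big)^p+2^{-D+O(k^2)}\leq 100^{-p},$$
where we used that $\Lambda\sqrt\varepsilon=O(k^{-1/2})$.

Next, let $\eta=(|W'_j-W'|-W'/8)_+$. Both $F_{b,c'}$ and $\eta$ are at most $2^{O(k^{16})}$. If $c'$ were uniform in $\F_q^m$ and independent of $\omega$, then $\eta$ would have negligible mean by \eqref{equ:sampling}. Our weighted measure has density at most $q^{|\Pi|}2^{2t_1}=2^{O(k^{17})}$ with respect to that one. Hence, $\|\eta\|_p^p$ is negligible, and
\begin{equation}\label{equ:ghost}
\|W'_j-1\|_p\leq\frac18+\frac98\|W'-1\|_p+\|\eta\|_p\leq\frac17.
\end{equation}

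\medskip\noindent
\emph{Step 4: returning to the true distribution.} Now choose $b\in\cB_\Pi$, $\omega$ and $\beta$, let $c=Q(y(\omega),\beta)$, and put $W_j=q^{-1}\kappa_j(\omega)F_{b,c}$. We show that for $0\leq i\leq p$, the difference
\begin{equation}\label{equ:moments}
\E[v(b)w(c)W_j^i]-\E[v(b)w(c')(W_j')^i]
\end{equation}
is negligible. Expand the $i$-th power using independent samples $x_1,\dots,x_i\sim\kappa_j(\omega)$ and $\alpha_1,\dots,\alpha_i$, and let $a_\ell=P(x_\ell,\alpha_\ell)$. The factors that involve $c$ form the function $g(c)=w(c)\prod_{\ell\leq i}h(a_\ell,c)$. It vanishes unless $c$ is orthogonal to every $a_\ell$, and we have $\langle x_\ell,y\rangle=0$. By Lemma \ref{lemma:pins}(3) and \eqref{equ:density}, the difference of $q^{-i}\E_\beta g(Q(y,\beta))$ and $\E_{c'\in C_\Pi(y)}g(c')$ is negligible in mean absolute value. The remaining factor $v(b)\prod_\ell u(a_\ell)s(a_\ell,b)$ is the same on both sides, and it is at most $2^{O(k^{17})}$. So \eqref{equ:moments} is indeed negligible.

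By the binomial theorem and \eqref{equ:ghost}, it follows that $\E[vw(W_j-1)^p]\leq 6^{-p}$ for $j=0,1$. Using that $z-1\leq z^p$ for $z\geq 0$, we have the pointwise bound
$$W_0-2W_1\leq 3\max_j|W_j-1|-1\leq 3^p(W_0-1)^p+3^p(W_1-1)^p.$$
Therefore, the advantage of the final configuration is
$$\adv=\E\big[vwT\cdot q\sigma_b\delta_c\,(W_0-2W_1)\big]\leq 2q\cdot 2\cdot 2^{-p}\leq 2^{2-3k}.$$
This contradicts \eqref{equ:lower}. The bound on $R(M_f)$ follows from Claim \ref{claim:corruption}.
\end{proof}

\section{Tensors of small rank}\label{sect:main}

In this section, we prove Theorems \ref{thm:main} and \ref{thm:quantum}. We start from the vector in subspace problem, for which we use the following sampling theorem as a black box. Let $\varsigma$ be the uniform probability measure on $S^{r-1}$, and let $\varsigma_H$ be the one on $S^{r-1}\cap H$.

\begin{theorem}[Klartag and Regev \cite{KR}]\label{thm:KR}
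There are constants $c_0,C_0>0$ such that the following holds for even $r$, with $\zeta=C_0e^{-c_0r^{1/3}}$. If $A\subset S^{r-1}$ is measurable and $\varsigma(A)\geq\zeta$, then a uniformly random subspace $H$ of dimension $r/2$ satisfies $|\varsigma_H(A)-\varsigma(A)|\leq\varsigma(A)/10$ with probability at least $1-\zeta$.
\end{theorem}

For every measurable $A$, it follows that $\E_H(|\varsigma_H(A)-\varsigma(A)|-\varsigma(A)/10)_+\leq2\zeta$. Indeed, if $\varsigma(A)<\zeta$, then this holds because $\E_H\varsigma_H(A)=\varsigma(A)$. Integrating over level sets, every measurable $F:S^{r-1}\to[0,1]$ satisfies
\begin{equation}\label{equ:KR}
\E_H\Big(|\varsigma_HF-\varsigma F|-\tfrac1{10}\varsigma F\Big)_+\leq 2\zeta.
\end{equation}

We need finite inputs and an exact promise. So we round the vector and the subspace, and cancel the rounding error with an inner product of two additional vectors. The next lemma shows that this preserves the sampling property. Put $N=r^6/8$.

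\begin{lemma}\label{lemma:slice}
Let $y'\in\{-1,0,1\}^N$ be a uniformly random vector with $N/2$ nonzero coordinates, and let $\theta=O(r^5)$ be an even integer. Let $F:\{-1,1\}^N\to[0,1]$ have mean $\varphi$, and let $F_\theta(y')$ be the mean of $F$ on $\{x':\langle x',y'\rangle=\theta\}$. Then
$$\E\Big(|F_\theta(y')-\varphi|-\tfrac1{100}\varphi\Big)_+\leq 2^{-\Omega(\sqrt r)}.$$
\end{lemma}

\begin{proof}
Let $n=N/2$, which is even, and let $p=\lceil\sqrt r\rceil$. As $\E F_\theta=\varphi$, we may assume that $\varphi\geq 2^{-p}$. The Fourier expansion of $F$ gives
$$F_\theta(y')=\sum_{I\subset[N]}\lambda_{|I|}\widehat F(I)\prod_{i\in I}y'_i,$$
where $\lambda_\ell$ is the mean of $z_1\cdots z_\ell$ over the vectors $z\in\{-1,1\}^n$ of sum $\theta$, and $\lambda_\ell=0$ for $\ell>n$. The monomials in $y'$ are orthogonal, and each is nonzero with probability at most $2^{-|I|}$. So the terms with $|I|>p$ have total $L^2$-norm at most $2^{-p/2}$.

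The number $\binom n\ell\lambda_\ell$ is the coefficient of $\xi^\ell$ in $(1+\xi)^{(n+\theta)/2}(1-\xi)^{(n-\theta)/2}$. On the circle $|\xi|=s$, this polynomial has modulus at most $\exp(|\theta|s+ns^2/2)$. Choosing $s=\ell/r^5$ and using $\binom n\ell\geq(n/\ell)^\ell$, we get $|\lambda_\ell|\leq(C/r)^\ell$ for $1\leq\ell\leq p$, with some constant $C$.

Let $F^{=\ell}$ be the degree $\ell$ part of $F$. By Bonami's inequality and its dual \cite[Chapter 9]{OD}, a polynomial $g$ of degree $\ell$ in random signs satisfies $\|g\|_p\leq p^{\ell/2}\|g\|_2$, and
$$\|F^{=\ell}\|_2\leq p^{\ell/2}\|F\|_{p/(p-1)}\leq p^{\ell/2}\varphi^{1-1/p}\leq 2p^{\ell/2}\varphi.$$
Let $g$ be the sum of the terms of $F_\theta$ with $1\leq|I|\leq p$. Conditioning on the support of $y'$, we get
$$\|g\|_p\leq 2\varphi\sum_{\ell=1}^p(Cp/r)^\ell\leq\frac{\varphi}{200}.$$
Hence, $\E(|g|-\varphi/100)_+\leq(\varphi/100)^{1-p}\|g\|_p^p\leq 2^{-p}$, which finishes the proof.
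\end{proof}

Now we define the two-party problem. Let $\widehat X$ be the set of vectors $\hat x=(2zz^T,x')$, where $z\in\mathbb{Z}^r$, $|\|z\|_2-r^2|\leq r$, and $x'\in\{-1,1\}^N$. Let $\widehat Y$ be the set of vectors $\hat y=(V,y')$, where $V$ is a symmetric $r\times r$ integer matrix with eigenvalues in $[-r,r^2+r]$, and $y'\in\{-1,0,1\}^N$. Both are subsets of $\mathbb{Z}^{r^2+N}$, and
$$\langle\hat x,\hat y\rangle=2z^TVz+\langle x',y'\rangle,\qquad|\langle\hat x,\hat y\rangle|\leq 17r^6.$$
Let $q$ be the smallest prime greater than $100r^6$. Let $X$ and $Y$ consist of the vectors
$$x=(\hat x\otimes\hat x,\ \hat x)\qquad\text{and}\qquad y=(\hat y\otimes\hat y,\ -2r^6\hat y),$$
reduced modulo $q$. Then $x$ determines $\hat x$, $y$ determines $\hat y$, and
$$\langle x,y\rangle=\langle\hat x,\hat y\rangle\big(\langle\hat x,\hat y\rangle-2r^6\big)\pmod q.$$
Thus, $\langle x,y\rangle=0$ if and only if $\langle\hat x,\hat y\rangle\in\{0,2r^6\}$. On such pairs, set $f(x,y)=\langle\hat x,\hat y\rangle/(2r^6)$.

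\begin{lemma}\label{lemma:problem}
The orthogonality problem $f$ is $K$-sampling for some $K=\Theta(r^{1/3})$.
\end{lemma}

\begin{proof}
Let $\omega=(H,y')$, where $H$ is as in Theorem \ref{thm:KR}, $y'$ is as in Lemma \ref{lemma:slice}, and they are independent. Let $\mathrm{pr}_H$ be the orthogonal projection to $H$, and let $V$ be the entrywise rounding of $r^2\mathrm{pr}_H$. As $\|V-r^2\mathrm{pr}_H\|\leq r/2$ in operator norm, we have $(V,y')\in\widehat Y$. This defines $y(\omega)$.

Let $H_1=H$ and $H_0=H^\perp$. To draw from $\kappa_j(\omega)$, choose a unit vector $e\sim\varsigma_{H_j}$, and let $z$ be the rounding of $r^2e$. Then $\|z-r^2e\|_2\leq\sqrt r/2$, so $z^TVz=jr^6+O(r^5)$. Put $\theta=2(jr^6-z^TVz)$, and choose $x'$ uniformly subject to $\langle x',y'\rangle=\theta$. Then $\langle\hat x,\hat y\rangle=2jr^6$, as required. After averaging over $\omega$, the vectors $e$ and $x'$ are uniform and independent. Let $\nu$ be the resulting law of $x$.

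View a function $F:X\to[0,1]$ as a function of $(e,x')$, and let $\bar F(e)=\E_{x'}F(e,x')$. Applying Lemma \ref{lemma:slice} for each fixed $H$ and $e$, we get
$$|\kappa_j(\omega)F-\varsigma_{H_j}\bar F|\leq\tfrac1{100}\varsigma_{H_j}\bar F+\eta_1(\omega),$$
where $\eta_1\geq0$ has mean $2^{-\Omega(\sqrt r)}$. By \eqref{equ:KR}, we also have $|\varsigma_{H_j}\bar F-\nu F|\leq\nu F/10+\eta_2(\omega)$, where $\eta_2\geq 0$ has mean at most $2\zeta$. As $1/10+11/1000<1/8$, these imply \eqref{equ:sampling}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M_r=M_f$, with $K$ given by Lemma \ref{lemma:problem}. The indices are vectors and matrices over $\F_q$ of size $r^{O(1)}$. We extend $M_r$ by zeros to the bit strings that are not valid indices. Its entries can be computed in time $r^{O(1)}$ by linear algebra. As $q=O(r^6)$, Theorem \ref{thm:lift} gives $R(M_r)=\Omega(r^{1/54})$.

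If $a=P(x,\alpha)$ for some $x\in X$, then $x$ is unique, and we write $\hat x(a,b)$ for the corresponding element of $\widehat X$. Otherwise, let $\hat x(a,b)=0$. Define $\hat y(b,c)$ similarly. When both vectors exist, we have $\langle a,c\rangle=\langle x,y\rangle$. Therefore, every entry of $M_r$ satisfies
$$M_r(a,b,c)=\frac{1}{2r^6}\sum_{i=1}^{r^2+N}\hat x_i(a,b)\,\hat y_i(b,c)\,\mathbf 1[\langle a,c\rangle=0].$$
So $\crk(M_r)\leq r^2+N\leq r^6$. The first $r^2$ summands have size $O(r^6)$, and the other $N$ have size at most $1$. Hence, $\|M_r\|_{\cyl}=O(r^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quantum}]
With one bit each, the players announce whether $x$ exists, whether $y$ exists, and whether $\langle a,c\rangle=0$. If any of these fails, the output is $0$. Otherwise, let $j=M_r(a,b,c)$. As $|\langle x',y'\rangle|\leq N$, we have $|z^TVz-jr^6|\leq r^6/16$. The player who sees $(a,b)$ knows $z$ up to sign, and sends the state $z/\|z\|_2$ using $\lceil\log_2r\rceil$ qubits. The player who sees $(b,c)$ performs the two-outcome measurement with accepting operator $(V+rI)/(r^2+2r)$. The acceptance probability is $z^TVz/r^6+O(1/r)$, which is within $1/10$ of $j$.
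\end{proof}

\section{Tensors of bounded norm}\label{sect:blocky}

In this section, we prove Theorem \ref{thm:blocky}. The third player again checks a promise, but now it is hidden by Ramsey theory. We use two classical results.
\begin{itemize}
\item (Ne\v set\v ril and R\"odl \cite{NR}) For every bipartite graph $\Gamma$ and every number of colors, there is a bipartite graph $G$ with the following property. For every coloring of the four cycles of $G$, there is an induced copy of $\Gamma$, respecting the vertex classes, whose four cycles all have the same color.
\item (Product Ramsey theorem \cite{GRS}) Fix $k$ and the number of colors, and let $n$ be large. Color the $k$-tuples $(Z_1,\dots,Z_k)$ of subsets of $[n]$ of size $1$ or $2$. Then there are $4$-element sets $N_1,\dots,N_k\subset[n]$, such that the color of a tuple with $Z_i\subset N_i$ for all $i$ depends only on $(|Z_1|,\dots,|Z_k|)$.
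\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:blocky}]
Let $k=2^L+1$, and choose $n$ for $2^L$ colors. Let $\Gamma$ be the bipartite graph between two copies of $[n]^k$, in which $x$ and $y$ are adjacent if their Hamming distance is $1$ or $2$. Choose $G$ for $\Gamma$ and $2^L$ colors. Let $A$ and $C$ be the vertex classes of $G$, and let $B$ be the set of induced embeddings of $\Gamma$ into $G$ that respect the classes. Set $M(a,b,c)=1$ if and only if $a=b(x)$ and $c=b(y)$ for some $x,y$ at distance $1$.

For $I\subset[k]$, let $M_I(a,b,c)=1$ if and only if $a=b(x)$ and $c=b(y)$ for some $x,y$ that agree on $I$. This tensor is blocky. If $I$ is uniformly random, then $x$ and $y$ agree on $I$ with probability $2^{-\mathrm{dist}(x,y)}$. Since the embeddings are induced,
$$M=\mathbf 1[ac\in E(G)]\cdot(4\,\E_IM_I-M_\emptyset).$$
Hence, $\|M\|_{\cyl}\leq 5$.

Now take $L$ blocky tensors, the $i$-th of which is given by $f_i,g_i,h_i$. Color each four cycle of $G$ by the set of those $i$ for which the alternating sum of $h_i$ along the cycle is zero. Fix an embedding $b$ on which this color is constant, and call $i$ \emph{balanced} if it belongs to the common color. Let $E_i$ be the set of edges $xy$ of $\Gamma$ such that the $i$-th tensor is $1$ at $(b(x),b,b(y))$. For fixed $b$, the alternating sum of $f_i+g_i$ along a four cycle is zero. So if $i$ is balanced, then $E_i$ never contains exactly three edges of a four cycle. If $i$ is not balanced, then $E_i$ never contains all four.

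Say that an edge $xy$ has \emph{type} $J\subset[k]$ if $x_\ell<y_\ell$ for $\ell\in J$, and $x_\ell=y_\ell$ for $\ell\notin J$. By the product Ramsey theorem, we can restrict each coordinate to four values, so that the set $\{i:xy\in E_i\}$ depends only on the type $J$ of $xy$. Call this set $\chi(J)$. As $k>2^L$, we may assume that $\chi(\{1\})=\chi(\{2\})$. Name the four values $0,1,2,3$ in increasing order, and fix all coordinates except the first two. We show that $\chi(\{1\})=\chi(\{1,2\})$.

Suppose that $i$ is not balanced. All edges of the four cycle $\{00,10\}\times\{20,30\}$ have type $\{1\}$, and all edges of $\{00,11\}\times\{22,33\}$ have type $\{1,2\}$. So $i$ belongs to neither set.

Suppose that $i$ is balanced. The edges of $\{01,10\}\times\{11,12\}$ have types $\{1\},\{2\},\{2\},\{1,2\}$, so $i\in\chi(\{1\})$ implies $i\in\chi(\{1,2\})$. The cycle $\{11,00\}\times\{22,21\}$ has three edges of type $\{1,2\}$ and one of type $\{1\}$, which gives the converse.

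Thus, the $L$ blocky tensors cannot tell an edge of type $\{1\}$ from an edge of type $\{1,2\}$. But $M$ is $1$ on the former and $0$ on the latter.
\end{proof}

\section{Concluding remarks}

Theorem \ref{thm:blocky} also holds for the usual nuclear norm of tensors, in which each factor depends on a single index. To see this, consider
$$M'\big((a,b),(b',c),(a',c')\big)=M(a,b,c)\,\mathbf 1[a=a',\ b=b',\ c=c'].$$
The last factor has nuclear norm $1$, so $M'$ has nuclear norm at most $5$. A Boolean tensor of nuclear norm at most $1$, restricted to the triples with $a=a'$, $b=b'$, $c=c'$, has cylinder norm at most $1$, so it is blocky. Hence, $M'$ is not a function of $L$ Boolean tensors of nuclear norm at most $1$.

Our results do not settle anything about the log-rank conjecture for two players, as the third player is essential for checking the promise. We made no attempt to optimize the exponent $1/54$. The sampling property is also stronger than a mere lower bound on communication, which leads to the following question.

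\begin{problem}
Can every orthogonality problem $f$ be lifted to a total function, whose randomized number-on-forehead complexity is polynomially related to the two-party randomized complexity of $f$, with only a polynomial increase in the input length?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AFKLM} A. Abboud, N. Fischer, Z. Kelley, S. Lovett, and R. Meka. New graph decompositions and combinatorial Boolean matrix multiplication algorithms. STOC 2024.

\bibitem{BNS} L. Babai, N. Nisan, and M. Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. J. Comput. System Sci. 45 (1992).

\bibitem{BGHJN} C. Beke, M. K. Goh, H. Hatami, S. Jaffe, and D. Naylor. A characterization of idempotent Schur multipliers. arXiv:2607.14316.

\bibitem{CFL} A. K. Chandra, M. L. Furst, and R. J. Lipton. Multi-party protocols. STOC 1983.

\bibitem{CA} A. Chattopadhyay and A. Ada. Multiparty communication complexity of disjointness. ECCC, 2008.

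\bibitem{CMS} A. Chattopadhyay, N. S. Mande, and S. Sherif. The log-approximate-rank conjecture is false. J. ACM 67 (2020).

\bibitem{FKN} U. Feige, J. Kilian, and M. Naor. A minimal model for secure computation. STOC 1994.

\bibitem{GRS} R. L. Graham, B. L. Rothschild, and J. H. Spencer. Ramsey Theory, 2nd edition. Wiley, 1990.

\bibitem{HHH} L. Hambardzumyan, H. Hatami, and P. Hatami. Dimension-free bounds and structural results in communication complexity. Israel J. Math. 253 (2023).

\bibitem{KLM} Z. Kelley, S. Lovett, and R. Meka. Explicit separations between randomized and deterministic number-on-forehead communication. STOC 2024.

\bibitem{KM} Z. Kelley and R. Meka. Strong bounds for 3-progressions. FOCS 2023.

\bibitem{KR} B. Klartag and O. Regev. Quantum one-way communication can be exponentially stronger than classical communication. STOC 2011.

\bibitem{LSS} T. Lee, G. Schechtman, and A. Shraibman. Lower bounds on quantum multiparty communication complexity. CCC 2009.

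\bibitem{LeeS} T. Lee and A. Shraibman. Disjointness is hard in the multiparty number-on-the-forehead model. Comput. Complexity 18 (2009).

\bibitem{LS} N. Linial and A. Shraibman. Lower bounds in communication complexity based on factorization norms. Random Structures Algorithms 34 (2009).

\bibitem{LS93} L. Lov\'asz and M. Saks. Communication complexity and combinatorial lattice theory. J. Comput. System Sci. 47 (1993).

\bibitem{NR} J. Ne\v set\v ril and V. R\"odl. Partitions of finite relational and set systems. J. Combin. Theory Ser. A 22 (1977).

\bibitem{OD} R. O'Donnell. Analysis of Boolean Functions. Cambridge University Press, 2014.

\bibitem{Raz} R. Raz. Exponential separation of quantum and classical communication complexity. STOC 1999.

\bibitem{T} I. Tomon. Factorization norms and Zarankiewicz problems. arXiv:2502.18429.

\end{thebibliography}
\end{document}
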